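# Improving on Benjamini–Hochberg at Every Mean Vector: A Stein Phenomenon in False Discovery Control

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Benjamini–Hochberg (BH) procedure is usually judged by its false discovery rate (FDR) and its power. We determine whether it is admissible for this pair of criteria when $n$ independent normal means are tested. At every nominal level, BH is admissible if $n\le 2$ and inadmissible if $n\ge 3$. The same holds when power is replaced by the false non-discovery rate. We then show that the improvement need not vanish as $n$ grows. We construct an empirical Bayes procedure whose FDR never exceeds that of BH and whose power is strictly larger at every nonzero mean vector. Asymptotically it has the power of the oracle rejection region, which can be twice that of BH.

## 1 Introduction

The procedure of Benjamini and Hochberg (1995) is the default way to screen many hypotheses. For independent tests at nominal level $\alpha$, its FDR is exactly $\pi_0\alpha$, where $\pi_0$ is the proportion of true nulls (Benjamini and Yekutieli, 2001). A basic decision theoretic question is whether anything is wasted. Can another procedure make more true discoveries, with no larger FDR, whatever the unknown effects are?

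Two lines of work come close to this question. Cohen and Sackrowitz (2005) proved that step-up procedures are inadmissible for $n\ge2$ when the risks are the expected *numbers* of false rejections and false acceptances, and they drew the analogy with Stein (1956a). Cohen and Sackrowitz (2007) also treated linear combinations of risks in which one component is the FDR. Lowering such a combination, however, may raise the FDR. In the second line, Solari and Goeman (2017) and Goeman (2026) enlarge the BH rejection set while keeping the FDR below $\alpha$. They may therefore spend the gap between $\pi_0\alpha$ and $\alpha$. To our knowledge, admissibility for the pair consisting of FDR and power has remained unsettled.

We settle it for independent normal means, and the answer changes at dimension three. With two tests BH cannot be improved, in contrast with the Cohen–Sackrowitz theorem for error counts. With three or more tests it can. The improvement exchanges rejections among three p-values lying near three consecutive critical values.

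Such an exchange gains very little by itself. In estimation, the rule of James and Stein (1961) does more: it never loses, and it gains substantially when the means have a structure that can be learned. We prove an analogue for testing. Sun and Cai (2007) showed that two-sided p-values lose power when the effects are asymmetric. Learning the asymmetry carries a small risk of being misled, and we show that the gain from the exchanges pays for this risk at every mean vector.

Section 2 formulates the problem and states the admissibility theorem. Section 3 constructs the exchanges. Section 4 develops the empirical Bayes procedure, and Section 5 discusses limitations. Proofs are given in the Supplementary Materials.

## 2 Admissibility of the BH Procedure

Let $X_i\sim N(\mu_i,1)$, $i=1,\dots,n$, be independent, and consider
$$H_{i0}:\mu_i=0\quad\text{vs.}\quad H_{ia}:\mu_i\ne0 .$$
Let $I$ be the set of nonnull indices, $n_0=n-|I|$ and $\pi_0=n_0/n$. A procedure chooses a rejection set, possibly at random. If it makes $R$ rejections, of which $V$ are false and $S$ are true, its risks are
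$$\mathrm{FDR}=E\frac VR,\qquad \mathrm{ETD}=E\,S,\qquad \mathrm{FNR}=E\frac{|I|-S}{n-R},$$
with $0/0=0$. The expected number of true discoveries, ETD, is $|I|$ times the average power. The FNR is the false non-discovery rate of Genovese and Wasserman (2002).

A procedure is *admissible* for a pair of criteria if no procedure is at least as good in both at every $\mu$, and strictly better in one at some $\mu$.

Fix $\alpha\in(0,1)$ and put $L=n/\alpha$. We rescale the p-values $p_i=2\bar\Phi(|X_i|)$ to $q_i=Lp_i$. BH rejects $\{i:q_i\le R\}$, where $R$ is the largest integer $k$ with $\#\{i:q_i\le k\}\ge k$.

Write $\psi_i=1\{i\text{ rejected}\}/R$, so that the FDR is the sum of $E\psi_i$ over the nulls. Let $R_i$ be the BH count after $q_i$ is set to zero. BH rejects $i$ exactly when $q_i\le R_i$, and then $R=R_i$. This gives the standard identity
$$E(\psi_i^{\rm BH}\mid X_{-i})=\alpha/n\quad\text{for every null } i. \tag{1}$$

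**Theorem 1.** *For every $\alpha\in(0,1)$, BH is admissible for (FDR, ETD) if and only if $n\le2$. The same is true for (FDR, FNR). When $n\ge3$, the improvement in ETD, respectively FNR, can be made strict at every $\mu\neq0$.*

Admissibility is proved in Supplementary Materials C. Inadmissibility follows from the two propositions of the next section.

## 3 Local Exchange Procedure

### 3.1 Construction

Once the number of rejections is fixed, the false discovery proportion is linear in the decisions. Wang, Han and Tong (2021, Theorem 1) use this fact to find the Bayes rule for $\mathrm{FNR}+\lambda\,\mathrm{FDR}$. We also split by the number of rejections. Each exchange gets a probability proportional to the relevant number, so the denominators cancel.

Let $n\ge3$, $h=\min(10^{-3},1-\alpha)$ and $\eta=n^{-5}$. Fix a set $T$ of three indices and $r\in\{0,\dots,n-3\}$. Order the values outside $T$ as $q_{(1)}\le\dots\le q_{(n-3)}$, put $q_{(0)}=0$, and define
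$$A_{T,r}=\{q_{(r)}\le r,\ \text{ and } q_{(j)}>j+3\text{ for all }j>r\}.$$
On this event BH rejects exactly the $r$ smallest values outside $T$. Inside $T$ it acts as the step-up procedure with critical values $r+1,r+2,r+3$.

For $u=1,2,3$, define the windows
$$u^+=(r+u,\ r+u+h),\qquad u^-=(r+u-h,\ r+u).$$
They lie in $(0,L)$. Each row of Table 1 gives one exchange for every distinct assignment of its windows to the indices of $T$. The exchange is *available* when $A_{T,r}$ holds and the three values lie in their assigned windows. It changes only the decisions in $T$.

**Table 1.** The exchanges.

| Windows | BH rejects in $T$ | Replace by | Size $k$ | Weight $\omega$ |
|---|---|---|---|---|
| $(2^+,3^+,3^+)$ | none | all three | 3 | 4 |
| $(3^-,3^-,3^-)$ | all three | none | 3 | 3 |
| $(1^+,3^-,3^-)$ | all three | none | 3 | 1 |
| $(2^-,2^-,3^+)$ | first two | none | 2 | 7 |
| $(1^+,2^+,3^+)$ | none | first two | 2 | 1 |
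| $(1^+,2^+,3^+)$ | none | first | 1 | 2 |

> **Algorithm 1 (local exchange, $\delta^{\rm loc}$).**
> 1. Run BH and list the available exchanges over all $T$ and $r$.
> 2. Select at most one of them, each with probability $\eta\,\omega\,(r+k)$.
> 3. Apply the selected exchange. If none is selected, keep the BH decision.

For each $T$, at most one event $A_{T,r}$ occurs. The selection probabilities therefore sum to at most $7n\binom n3\eta<1$.

To see where the weights come from, identify $u^-$ with $u^+$ and fix the positions of two members of $T$. The weights for adding and for withdrawing a rejection of the third member then balance. At positions $(3,3)$ we have $4=3+1$, at $(2,3)$ we have $4+1+2=7$, and at $(1,3)$ we have $1=1$.

### 3.2 Guarantees

The exchanges work under a condition much weaker than normality.

**Condition (LC).** The p-values are independent. Null p-values are uniform, and each nonnull p-value has a positive, nonincreasing, log-convex density.

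In the normal model, $q_i$ has density $\ell_{\mu_i}$, where
$$\ell_\mu(q)=L^{-1}e^{-\mu^2/2}\cosh(\mu z(q)),\qquad z(q)=\bar\Phi^{-1}\big(q/(2L)\big). \tag{2}$$
Since $z$ is positive, decreasing and convex on $(0,L)$, Condition (LC) holds. Write $g_i(t)=P(t<q_i<t+h)$.

**Proposition 1.** *Under (LC), $\mathrm{FDR}(\delta^{\rm loc})\le\pi_0\alpha$, and*
$$\mathrm{ETD}(\delta^{\rm loc})-\mathrm{ETD}({\rm BH})\ \ge\ \frac{\eta}{20}\sum_{T,r}P(A_{T,r})\sum_{i\in T\cap I}g_i(r+1)\prod_{j\in T\setminus\{i\}}g_j(r+3). \tag{3}$$
*The right side is positive whenever $I\neq\emptyset$.*

**Proposition 2.** *Run Algorithm 1 with only $r=n-3$, and with the weights $(1,1,0,2,0,1)$ in Table 1. Under (LC), its FDR is at most $\pi_0\alpha$. Its FNR is strictly smaller than that of BH whenever $I\ne\emptyset$.*

The proofs are in Supplementary Materials A and B.

## 4 Empirical Bayes Procedure Dominating BH

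### 4.1 Oracle Benchmark

Suppose that the empirical distribution of the means converges weakly to a probability measure $G\neq\delta_0$, and that $\pi_0\to\pi$. Let $\nu=N(0,1)$ and $F=G*\nu$. The likelihood ratio
$$\Lambda(x)=\frac{dF}{d\nu}(x)=\int e^{\mu x-\mu^2/2}\,dG(\mu)$$
is strictly convex. Its upper level sets therefore belong to the class $\mathcal C$ of complements of open intervals. Define
$$K(t)=\max_{\nu(\Gamma)=t}F(\Gamma),\qquad K_0(t)=F\{x:2\bar\Phi(|x|)\le t\}.$$
By the Neyman–Pearson lemma, the maximum is attained in $\mathcal C$. Both functions are concave, increase strictly from 0 to 1, and have infinite slope at 0. Hence the equations
$$K(\alpha u)=u,\qquad K_0(\alpha u)=u$$
have unique positive roots, denoted $u^*$ and $u_0$, and $u_0\le u^*<1$.

A rule that rejects when $X_i\in\Gamma$ has limiting marginal FDR $\pi\nu(\Gamma)/F(\Gamma)$. It makes $F(\Gamma)-\pi\nu(\Gamma)$ true discoveries per hypothesis. For $\pi>0$, the best such rule at the BH level $\pi\alpha$ achieves $(1-\pi\alpha)u^*$. Indeed, the constraint forces $\nu(\Gamma)\le\alpha u^*$, and $K(t)-\pi t$ is nondecreasing because $\Lambda\ge\pi$. This rule is the oracle of Sun and Cai (2007).

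### 4.2 Procedure and Main Result

Put
$$\varepsilon=n^{-1/8},\qquad m=\lceil n\varepsilon\rceil,\qquad M=n^{1/4},\qquad \zeta=\exp(-n^{3/5}).$$
Let $\mathcal E=\{\max_i|X_i|\le M\}$ and $\Gamma_u=\{x:2\bar\Phi(|x|)\le\alpha u\}$. Let $\mathcal C_n$ consist of the sets in $\mathcal C$ whose endpoints lie in $\{\Phi^{-1}(j/n):0\le j\le n\}$.

> **Algorithm 2 ($\delta^*$).** Independently of the data, choose one of three branches.
>
> **Exchange branch** (probability $1/n$). Run Algorithm 1.
>
> **Bonferroni branch** (probability $\zeta$). On $\mathcal E$, reject $\{i:q_i\le1\}$. Otherwise run BH.
>
> **Learning branch** (remaining probability).
> 1. Draw $m$ indices uniformly with replacement. Let $U$ be the set drawn and $\hat F$ the empirical measure of the $m$ sampled observations.
> 2. Let $\hat\Gamma$ maximize $\hat F(\Gamma)$ over $\Gamma\in\mathcal C_n$ subject to $\nu(\Gamma)\le\alpha(\hat F(\Gamma)-5\varepsilon)$. Break ties in a fixed order.
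> 3. Let $\hat u$ be the largest $u\in\{0,1/n,\dots,1\}$ with $\hat F(\Gamma_u)\ge u-2\varepsilon$.
> 4. If $\hat\Gamma$ exists, $\hat F(\hat\Gamma)\ge\hat u+\sqrt\varepsilon$ and $\mathcal E$ holds, reject $\{i\notin U:X_i\in\hat\Gamma\}\cup\{i:q_i\le1\}$. Otherwise run BH.

The learning branch supplies the asymptotic gain. The Bonferroni branch compensates for its rare excess in FDR. The exchange branch compensates for the power that the other two may lose.

**Theorem 2.** *Fix $\alpha\in(0,1)$.*

*(a) There is an $n(\alpha)$ such that, for all $n\ge n(\alpha)$ and all $\mu\in\mathbb R^n$,*
$$\mathrm{FDR}_\mu(\delta^*)\le\mathrm{FDR}_\mu({\rm BH}),\qquad \mathrm{ETD}_\mu(\delta^*)\ge \mathrm{ETD}_\mu({\rm BH}).$$
*The second inequality is strict if $\mu\ne0$.*

*(b) In the setting of Section 4.1, if $\max_i|\mu_i|\le n^{1/4}/2$ for all large $n$, then*
$$\frac{\mathrm{ETD}(\delta^*)}n\to(1-\pi\alpha)u^*,\qquad \frac{\mathrm{ETD}({\rm BH})}n\to(1-\pi\alpha)u_0 .$$

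The proof is in Supplementary Materials D. Part (a) places no restriction on the means. Using $\delta^{\rm loc}$ for $3\le n<n(\alpha)$ gives a sequence of procedures that dominates BH for every $n\ge3$ and attains the oracle.

We have $u^*>u_0$ unless the symmetric region $\Gamma_{u_0}$ is an upper level set of $\Lambda$. In particular, the limiting gain is positive whenever all effects have the same sign. For example, take $\alpha=0.05$, with 90% of the means equal to 0 and 10% equal to 2. In the limit, BH rejects when $|X_i|$ exceeds about 3.66 and has average power about 4.9%. The procedure $\delta^*$ rejects when $X_i$ exceeds about 3.27 and has average power about 10.1%.

### 4.3 Comparison with Existing Optimality Results

Sun and Cai (2007) attain their oracle asymptotically in a mixture model. Heller and Rosset (2021) and Nie and Wu (2023) find optimal FDR rules in the two-group model. These results compare procedures under a given distribution of effects. Theorem 2(a) compares them at every fixed mean vector and has no remainder term.

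Nie and Wu also show that randomizing between rejection regions can beat every fixed region. Our benchmark in Theorem 2(b) is the best fixed region, and we do not claim optimality among all rules.

## 5 Further Discussion

Our results concern what is possible in principle. The dominating procedures are randomized, and they can withdraw a rejection when a p-value decreases. We have not optimized the constants, and the threshold $n(\alpha)$ given by the proof is far beyond practical sizes. We also do not claim that the new procedures are themselves admissible. Correlated statistics and composite null hypotheses are not covered.

## Supplementary Materials

### A. Proof of Proposition 1

At most one exchange is applied, so the effects of different pairs $(T,r)$ add. Fix one pair and put $J=T\cap I$. Throughout, $\{i,j,l\}=T$, unmarked sums run over $T$, and $\sum_{i\ne j}$ runs over ordered pairs.

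**Window probabilities.** Divide the probabilities that $q_i$ lies in $1^+,2^-,2^+,3^-$ by $g_i(r+3)$. Call the ratios $w_i,\bar x_i,x_i,y_i$, respectively. All four equal 1 for a null.

As an integral of translates of a log-convex nonincreasing function, $g_i$ is log-convex and nonincreasing. Hence
$$x_i\ge1,\qquad w_i\ge x_i^2,\qquad 1\le y_i\le x_i^h,\qquad x_i\le\bar x_i\le x_i(w_i/x_i)^h .$$
Put
$$u_i=x_i-1,\quad v_i=w_i-x_i,\quad \sigma_i=u_j+u_l,\quad s_i=x_j+x_l=2+\sigma_i,\quad W=\sum v_is_i .$$
Then $v_i\ge u_i+u_i^2$. The weighted AM–GM inequality gives, for $B\subseteq T$,
$$\prod_{i\in B}y_i\le1+h\sum_{i\in B}u_i,\qquad \bar x_i\bar x_j\le x_ix_j+h(v_ix_j+v_jx_i). \tag{4}$$

**Effect of the exchanges.** Let $\kappa=\eta P(A_{T,r})\prod_{i\in T}g_i(r+3)$. Consider the probability that $i$ is rejected and exactly $k$ members of $T$ are rejected. By Table 1, it changes by $\kappa(r+k)c_{ik}$, where
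$$
\begin{aligned}
c_{i1}&=2w_is_i,\\
c_{i2}&=w_is_i+x_i(w_j+w_l)-7\bar x_i(\bar x_j+\bar x_l),\\
c_{i3}&=4(x_i+x_j+x_l)-3y_iy_jy_l-w_iy_jy_l-w_jy_iy_l-w_ly_iy_j .
\end{aligned}
$$
Set $D_i=\sum_kc_{ik}$ and $P_i=\sum_kk\,c_{ik}$. Then $E\psi_i$ changes by $\kappa D_i$, and the probability of rejecting $i$ changes by $\kappa(rD_i+P_i)$.

An index $a\notin T$ is affected only if $r\ge1$ and it is one of the $r$ rejected indices. Since $(r+k)\{1/(r+k)-1/r\}=-k/r$, the change in $E\psi_a$ is
$$-\frac\kappa r\,P(a\text{ rejected}\mid A_{T,r})\sum D_i .$$
It therefore suffices to prove
$$\text{(i) } D_i\le0\text{ for }i\in T\setminus J,\qquad \text{(ii) }\sum D_i\ge0,\qquad \text{(iii) }\sum_{i\in J}P_i\ge\frac1{20}\sum_{i\in J}w_i .$$
Indeed, (i) and (ii) give the FDR bound. They also give $\sum_JD_i\ge0$, which together with (iii) gives (3).

**Proof of (i).** For a null $i$,
$$D_i=4(1-y_jy_l)+w_j(1-y_l)+w_l(1-y_j)+7(x_j-\bar x_j+x_l-\bar x_l)\le0 .$$

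**Error from the window width.** A superscript 0 will mean that every $\bar x$ is replaced by $x$ and every $y$ by 1. Then $c_{i1}^0=c_{i1}$ and $c^0_{ik}\ge c_{ik}$. We have $\sum u_i\le W/2$ and
$$\sum w_i\sigma_i=\sum v_i\sigma_i+\sum u_is_i\le2W .$$
So (4) yields $c^0_{i3}-c_{i3}\le3.5hW$ and $\sum(c^0_{i2}-c_{i2})\le14hW$. Consequently
$$\sum(D_i^0-D_i)\le25hW,\qquad \sum_{i\in J}(P_i^0-P_i)\le60hW. \tag{5}$$

**Proof of (ii).** Expanding and using $u_i\le v_i$,
$$\sum D_i^0=\sum\{v_i(4s_i-3)-3u_i(s_i-1)\}\ge W .$$
Now apply (5).

**Proof of (iii).** We have
$$P_i^0=w_i(4s_i-3)+(2x_i-3)(w_j+w_l)-14x_is_i+12x_i+12s_i-9 .$$
We claim that
$$\sum_{i\in J}\big(P_i^0-w_is_i/10\big)\ge0. \tag{6}$$
For $i\in J$, the coefficient of $w_i$ in (6) is at least $3.9s_i-5>0$. It is thus enough to take $w_i=x_i^2$. In that case
$$P_i^0=2-2u_i+5u_i^2+\sigma_i(4u_i^2-2u_i)+(u_j^2+u_l^2)(2u_i-1).$$
Let $Q=\sum_{i\ne j}u_i^2u_j$, and recall that $u_i=0$ outside $J$. Using $2u_iu_j\le5u_i^2u_j+u_j/5$, we obtain
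$$\sum_JP_i^0\ \ge\ \sum_J(2-2u_i+3u_i^2)+6Q-2\sum_{i\ne j}u_iu_j\ \ge\ \sum_J(2-2.4u_i+3u_i^2)+Q .$$
On the other hand,
$$\sum_Jx_i^2s_i\le\sum_J2(1+u_i^2)(2+\sigma_i)\le4\sum_J(1+u_i+u_i^2)+2Q .$$
Since $1.6-2.8u+2.6u^2>0$ for all $u$, (6) follows.

Finally, $W\le\sum_Jw_is_i$ and $s_i\ge2$. By (5) and (6),
$$\sum_JP_i\ge(0.1-0.06)\sum_Jw_is_i\ge\frac1{20}\sum_Jw_i .\qquad\square$$

### B. Proof of Proposition 2

Keep the notation of Part A and label $T=\{1,2,3\}$. With the new weights,
$$c_{i1}=w_is_i,\qquad c_{i2}=-2\bar x_i(\bar x_j+\bar x_l),\qquad c_{i3}=C:=x_1+x_2+x_3-y_1y_2y_3 .$$

**FDR.** For a null $i$, we have $D_i=1-y_jy_l+2(x_j-\bar x_j+x_l-\bar x_l)\le0$. Also,
$$\sum D_i^0=\sum(v_i-u_i)s_i+\sum u_i\ge W/2,$$
because $\sum u_is_i\le2\sum u_i+2\sum u_i^2\le2\sum u_i+\sum(v_i-u_i)s_i$. No weight has increased, so (5) still applies. Thus (i) and (ii) hold, and the FDR bound follows.

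**FNR.** On $A_{T,n-3}$, every index outside $T$ is rejected. Let $\gamma(B)$ be the decrease in the false non-discovery proportion when $B\subseteq T$ is rejected instead of the empty set. The FNR decreases by $\kappa H$, where
$$H=(r+3)C\gamma(T)-2(r+2)\sum_{i<j}\bar x_i\bar x_j\gamma(\{i,j\})+(r+1)\sum w_is_i\gamma(\{i\}).$$
If $J=\emptyset$, then $H=0$. We show that $H>0$ otherwise.

*Case $J=T$.* Here $\gamma(T)=1$ and all other values vanish. By (4), $C\ge2$, so $H>0$.

*Case $J=\{1\}$.* Now $\gamma=1/3$ on sets containing 1, $\gamma(\{2\})=\gamma(\{3\})=-1/6$, and $\gamma(\{2,3\})=-2/3$. Write $x=x_1$ and $w=w_1$. By (4),
$$
\begin{aligned}
3H&\ge(r+3)(x+1)-4(r+2)(x-1)+(r+1)(2w-x-1-11hw)\\
&\ge r(1.9x^2-4x+4)+(1.9x^2-6x+10)>0 .
\end{aligned}
$$

*Case $J=\{1,2\}$.* Now $\gamma=2/3$ on $T$ and $\{1,2\}$. It is $1/6$ on $\{1\}$ and $\{2\}$, and $-1/3$ on the other nonempty sets. Put $\xi=\sqrt{x_1x_2}$ and $Z=w_1s_1+w_2s_2$. Then $2\xi\le s_3\le Z$ and $Z\ge2\xi^3+2\xi^2$. By (4),
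$$
\begin{aligned}
6H&\ge4(r+3)s_3+(r+2)(4s_3-8\xi^2)+(r+1)(Z-2s_3-28hZ)\\
&\ge r\xi(12-6.2\xi+1.8\xi^2)+\xi(36-14.2\xi+1.8\xi^2)>0 .
\end{aligned}
$$
All four quadratics in these two cases have negative discriminant. Since $\kappa>0$, summing over $T$ completes the proof. $\square$

### C. Proof of Theorem 1 for $n\le2$

Suppose $\delta$ is at least as good as BH for one of the two pairs of criteria. We show that $\delta$ equals BH almost everywhere.

Average $\delta$ over sign changes of the observations. The risks of BH are invariant under sign changes of $\mu$, so the averaged procedure is still at least as good. If the average equals the nonrandomized BH rule, then so does $\delta$. We may therefore assume that $\delta$ depends only on the $q_i$. For $n=1$, the claim is now the uniqueness part of the Neyman–Pearson lemma.

Let $n=2$. We use distant alternatives, a device of Birnbaum (1955) and Stein (1956b). Write $P_t$ for the law of $q_1$ when $\mu_1=t$. By (2), $\ell_t(q)/P_t(q_1>b)\to\infty$ as $t\to\infty$, for each $q<b$. Fatou's lemma then shows that, for $g\ge0$,
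$$\int g\,\ell_t=O\big(P_t(q_1>b)\big)\quad\Longrightarrow\quad g=0\text{ a.e. on }(0,b). \tag{7}$$

Let $a(q)$ and $c(q)$ be the probabilities of making exactly one and exactly two rejections. Let $\Delta$ denote the value under $\delta$ minus the value under BH.

**Claim.** Let $b\in\{1,2\}$. Suppose that, for all $t>0$,
$$E_{(t,0)}[\Delta c;\,q_1<b]\le2P_t(q_1>b),\qquad E_{(t,1)}[\Delta c;\,q_1<b]\ge-2P_t(q_1>b).$$
Then $\Delta c=0$ a.e. on $\{q_1<b\}$.

To prove this, note that $c^{\rm BH}=1\{q_2\le2\}$ on $\{q_1<b\}$. So $-\Delta c\,\{\ell_1(q_2)-\ell_1(2)\}$ is nonnegative there. Its integral against $\ell_t(q_1)$ over that set is at most $2\{1+L\ell_1(2)\}P_t(q_1>b)$. The claim follows from (7), since $\ell_1$ is strictly decreasing.

*Step 1.* At $\mu=(t,0)$, BH misses the signal with probability at most $P_t(q_1>1)$. Under either criterion, $\delta$ misses it with at most twice this probability. By (7), $\delta$ rejects the first hypothesis a.e. on $\{q_1<1\}$.

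*Step 2.* On $\{q_1<1\}$, the two procedures now differ only through $c$. The FDR inequality at $(t,0)$ gives the first hypothesis of the Claim with $b=1$. The ETD or FNR inequality at $(t,1)$ gives the second. By symmetry, $\delta$ equals BH a.e. on $\{\min(q_1,q_2)<1\}$.

*Step 3.* When both values exceed 1, BH never makes exactly one rejection. Hence $\Delta a\ge0$ a.e. The FDR inequality at $\mu=0$ gives $E_0(\Delta a+\Delta c)\le0$. Letting $\mu=(t,t)\to0$ gives $E_0(\Delta a+2\Delta c)\ge0$ under the ETD criterion, and $E_0\Delta c\ge0$ under the FNR criterion. In either case $\Delta a=0$ a.e.

*Step 4.* It follows that $E_{(t,0)}\Delta c\le0\le E_{(t,1)}\Delta c$. The Claim with $b=2$ gives $\Delta c=0$ a.e. on $\{q_1<2\}$. On $\{q_1>2\}$ we have $\Delta c\ge0$, while $E_0\Delta c\le0$. Hence $\Delta c=0$ a.e.

Thus $\delta$ equals BH a.e. $\square$

### D. Proof of Theorem 2

In D.1–D.3, $n$ is larger than a threshold depending only on $\alpha$.

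We use the Dvoretzky–Kiefer–Wolfowitz inequality in the form of Massart (1990). For $N$ i.i.d. observations, the empirical distribution function is uniformly within $t$ of the true one, except with probability at most $2e^{-2Nt^2}$.

Let $F_n$ be the empirical measure of all $n$ observations, and let $V(\Gamma)$ count the null observations in $\Gamma$. Define
$$\mathcal G_1=\Big\{\sup_{\Gamma\in\mathcal C}|\hat F(\Gamma)-F_n(\Gamma)|\le2\varepsilon\Big\},\qquad \mathcal G_2=\Big\{\sup_{\Gamma\in\mathcal C}|V(\Gamma)-n_0\nu(\Gamma)|\le2n\varepsilon\Big\}.$$
With $\beta=2\exp(-2n^{5/8})$, we have
$$P(\mathcal G_1^c\mid X)\le\beta,\qquad P(\mathcal G_2^c\mid X_I)\le\beta. \tag{8}$$

Let $\mathcal S$ be the event that $\hat\Gamma$ exists and $\hat F(\hat\Gamma)\ge\hat u+\sqrt\varepsilon$. Primes refer to the rejection set displayed in step 4 of the learning branch. Unprimed $R$, $S$ and $\psi_i$ refer to BH.

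On $\mathcal S$, put $\rho=n(\hat F(\hat\Gamma)-4\varepsilon)$, which lies in $[n\varepsilon,n]$. Since $F_n(\Gamma_{R/n})=R/n$ and $m\le2n\varepsilon$,
$$R'\ge\rho\ge n\hat u\ge R\qquad\text{on }\mathcal S\cap\mathcal G_1. \tag{9}$$

#### D.1 False discovery rate

We may assume $n_0\ge1$. Put $\tau=2\bar\Phi(M)\le2e^{-\sqrt n/2}$. By (1), every null $i$ satisfies
$$E(\psi_i1\{|X_i|\le M\}\mid X_{-i})\ge\alpha/n-\tau. \tag{10}$$

*Learning branch.* We show that $E[1_{\mathcal S\cap\mathcal E}(1_{\mathcal G_1}\psi_i'-\psi_i)]\le0$ for each null $i$. Condition on the sampled indices.

If $i\in U$, then $\psi_i'=1\{q_i\le1\}/R'$. BH rejects every $q_i\le1$, so the inequality holds pointwise by (9).

If $i\notin U$, condition also on $X_{-i}$. This fixes $\mathcal S$, $\hat\Gamma$ and $\rho$. On $\mathcal S$, the conditional mean of $1_{\mathcal G_1}\psi_i'$ is at most
$$\frac{\nu(\hat\Gamma)+\alpha/n}{\rho}\le\frac\alpha n-\frac{\alpha(\varepsilon-1/n)}{\rho}\le\frac\alpha n-\tau .$$
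Comparison with (10) proves the inequality.

Since $\sum_i\psi_i'\le1$, (8) now shows that this branch raises the FDR by at most $\beta P(\mathcal E)$.

*Bonferroni branch.* Fix a null $i$ and any $j\ne i$. Condition on a value of $X_{-i}$ in $[-M,M]^{n-1}$. By (10), the conditional mean of $\psi_i$ changes by at most
$$\tau-\frac{\alpha}{2n}1\{q_j\le1\}.$$
The density of $q_j$ is nonincreasing, so $P(q_j\le1\mid|X_j|\le M)\ge\alpha/n-\tau\ge\alpha/(2n)$. This branch therefore lowers the FDR by at least $\alpha^2P(\mathcal E)/(8n^2)$.

The exchange branch does not raise the FDR. Since $\zeta\alpha^2/(8n^2)\ge\beta$, the FDR assertion follows.

#### D.2 Possible loss of power

On $\mathcal S\cap\mathcal G_1\cap\mathcal G_2$, we have $\nu(\hat\Gamma)\le\alpha F_n(\hat\Gamma)$. Hence
$$S'\ge nF_n(\hat\Gamma)-V(\hat\Gamma)-m\ge(1-\pi_0\alpha)\,nF_n(\hat\Gamma)-4n\varepsilon,$$
$$S=R-V(\Gamma_{R/n})\le(1-\pi_0\alpha)R+2n\varepsilon .$$
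On this event, therefore, $S'-S\ge n\{(1-\alpha)(\sqrt\varepsilon-2\varepsilon)-6\varepsilon\}\ge0$.

The learning and Bonferroni branches both agree with BH outside $\mathcal E$, and both reject every $q_i\le1$. So neither loses more true discoveries than
$$Y=1\Big\{\max_{i\in I}|X_i|\le M\Big\}\cdot\#\{i\in I:q_i>1\}.$$
The variable $Y$ depends only on $X_I$. By (8), these two branches together lower the ETD of $\delta^*$ by at most
$$(\zeta+2\beta)\,EY\le2\zeta\,EY. \tag{11}$$

#### D.3 The exchanges cover the loss

Let $I\ne\emptyset$ and $d=\mathrm{ETD}(\delta^{\rm loc})-\mathrm{ETD}({\rm BH})>0$. We show that, uniformly in $\mu$,
$$EY\le e^{4\sqrt n}\,d. \tag{12}$$
By (11), the net gain of $\delta^*$ is then at least $d\,(1/n-2\zeta e^{4\sqrt n})>0$, which proves part (a).

*One nonnull.* Let $I=\{i\}$. In (3), take $r=0$ and any $T$ containing $i$. First condition on the event that all $n-3$ outside values exceed 3. Then apply the equality of Simes (1986), which is (1) summed under the global null. This gives
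$$P(A_{T,0})=\Big(1-\frac3L\Big)^{n-3}\Big(1-\frac{n-3}{L-3}\Big)\ge e^{-3}(1-\alpha).$$
By monotonicity of the density, $g_i(1)\ge(h/L)P(q_i>1)\ge(h/L)EY$. Therefore
$$d\ge\frac{\eta}{20}\,e^{-3}(1-\alpha)\Big(\frac hL\Big)^3EY,$$
which implies (12).

*At least two nonnulls.* We first show that every triple $T$ satisfies
$$\sum_rP(A_{T,r})\ge e^{-3}. \tag{13}$$
Let $r$ be the largest $j$ with $q_{(j)}\le j+3$, and let $O$ index the $r$ smallest values outside $T$. The event that $O$ equals a given set is the intersection of two events. One requires $q_j\le r+3$ for every $j$ in that set. The other involves only the remaining outside values.

Given $O$, its values are thus independent, with nonincreasing densities on $(0,r+3]$. If $r\geq1$, all are at most $r$ with probability at least $\{r/(r+3)\}^r\ge e^{-3}$. If $r=0$, the event $A_{T,0}$ already holds. This proves (13).

We next choose a triple $T$ meeting $I$, and a set $B\subseteq I$ with $|B|\le6$, such that
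$$\sum_{j\in B}\mu_j^2\ge2\sum_{j\in T}\mu_j^2 .$$
If $n_0\ge2$, let $T$ consist of two nulls and the weakest nonnull, and let $B$ be any two nonnulls. If $n_0\le1$, let $T$ index the three smallest $|\mu_j|$ and $B$ the six largest.

By (2), every window has probability at least $(h/L)e^{-\mu_j^2/2}$. So (3) and (13) give
$$d\ge\frac{\eta}{20}\,e^{-3}\Big(\frac hL\Big)^3\exp\Big(-\frac12\sum_{j\in T}\mu_j^2\Big).$$
Also, $P(|X_j|\le M)\le e^{-(|\mu_j|-M)_+^2/2}\le e^{M^2/2-\mu_j^2/4}$. Therefore
$$EY\le n\prod_{j\in B}P(|X_j|\le M)\le n\,e^{3\sqrt n}\exp\Big(-\frac12\sum_{j\in T}\mu_j^2\Big).$$
These two bounds prove (12).

#### D.4 Limiting power

The distribution function of $F_n$ converges in probability to that of $F$ at each point, by weak convergence and Chebyshev's inequality. The limit is continuous, so the convergence is uniform. Together with (8), this shows that, uniformly over $\mathcal C$ and in probability,
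$$F_n\to F,\qquad \hat F\to F,\qquad V/n\to\pi\nu .$$

The function $K_0(\alpha u)-u$ is positive on $(0,u_0)$ and negative on $(u_0,1]$. Hence $R/n\to u_0$, as in Genovese and Wasserman (2002), and also $\hat u\to u_0$. It follows that $S/n\to(1-\pi\alpha)u_0$.

For $0<u<u^*$, the Neyman–Pearson region with $\nu(\Gamma)=\alpha u$ has $F(\Gamma)>u$. Its approximation in $\mathcal C_n$ is therefore feasible with probability tending to one. Conversely, feasibility gives
$$\hat F(\hat\Gamma)\le K\big(\alpha\hat F(\hat\Gamma)\big)+o_P(1).$$
Together these imply $\hat F(\hat\Gamma)\to u^*$.

Moreover, $\nu(\hat\Gamma)\le\alpha\hat F(\hat\Gamma)$ and $K(\nu(\hat\Gamma))\ge F(\hat\Gamma)\to K(\alpha u^*)$. Since $K$ is strictly increasing, $\nu(\hat\Gamma)\to\alpha u^*$. The sets $U$ and $\{i:q_i\le1\}$ have size $o_P(n)$, so $S'/n\to(1-\pi\alpha)u^*$.

The learning branch is chosen with probability tending to one, and $P(\mathcal E^c)\le2n\bar\Phi(M/2)\to0$. If $u^*>u_0$, then $P(\mathcal S)\to1$. If $u^*=u_0$, both outcomes of step 4 have the same limit. Bounded convergence proves part (b). $\square$
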